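\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}

\title{Equality of the random and non-random fluctuation exponents in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be the passage time and $g$ the time constant of first-passage percolation on $\Z^d$, $d\geq 2$. We prove that $\E|T(0,x)-\E T(0,x)|\leq C(1+\E T(0,x)-g(x))$ for every $x$. For weights with an exponential moment we also prove a converse. After maximizing over $|x|\leq n$, the non-random fluctuation $\E T(0,x)-g(x)$, every $L^p$ norm of $T(0,x)-\E T(0,x)$ and the scale of exponential concentration agree up to a factor $n^{o(1)}$. This is the relation $\gamma=\chi$, with no hypothesis on the existence of exponents or on the limit shape. For continuous weights in the plane, both exponents are at least $1/5$. For general weakly dependent sub-additive processes, we remove the loss in the bound of Auffinger, Damron and Hanson at $\chi=1/2$, and we need only that the variance is $o(n)$.
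\end{abstract}

\section{Introduction}

\subsection{Sub-additive processes}

Let $\{X_{m,n}:0\leq m<n\}$ be square integrable random variables such that
\begin{enumerate}
\item $X_{l,n}\leq X_{l,m}+X_{m,n}$ for $l<m<n$;
\item the shift $\{X_{m,n}\}\mapsto\{X_{m+1,n+1}\}$ preserves the law and is ergodic;
\item $\inf_n \E X_{0,n}/n>-\infty$.
\end{enumerate}
By Kingman's theorem \cite{Kingman}, $X_{0,n}/n$ converges almost surely and in $L^1$ to $g=\inf_n\E X_{0,n}/n$. The error $X_{0,n}-ng$ is the sum of a \emph{random fluctuation} $X_{0,n}-\E X_{0,n}$ and a \emph{non-random fluctuation} $\E X_{0,n}-ng\geq0$. This paper compares their sizes.

Our principal example is first-passage percolation (FPP); see \cite{ADH50}. The edges of $\Z^d$, $d\geq2$, carry i.i.d.\ nonnegative weights $t_e$. The time $T(\pi)$ of a path is the sum of its weights, and $T(u,v)$ is the infimum of $T(\pi)$ over paths from $u$ to $v$. We always assume
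\begin{equation}\label{eq:standing}
\Pro(t_e=0)<p_c(d)\quad\text{and}\quad \E t_e^2<\infty,
\end{equation}
where $p_c(d)$ is the threshold of bond percolation. Then geodesics exist, $X_{m,n}=T(mx,nx)$ satisfies 1--3 for $x\neq0$, and its limit $g(x)$ extends to a norm on $\R^d$. We write $|x|=\|x\|_\infty$ and
\[
h(x)=\E T(0,x),\qquad a(x)=h(x)-g(x)\geq0 .
\]

\subsection{The rate of convergence}

Suppose that the random and non-random fluctuations grow like $n^\chi$ and $n^\gamma$. In FPP one expects $\gamma=\chi$. Each of the two inequalities is known under an unverified hypothesis.

Alexander's method \cite{Alexander} gives $\gamma\leq\chi$ if the passage time has exponential tails on the scale $n^\chi$ (see also \cite{Chatterjee}). A bound on the variance is not a sufficient input for it.

Auffinger, Damron and Hanson \cite[Theorem~2.3]{ADH} proved $\gamma\geq\chi$ for weakly dependent sub-additive processes. They assume that the $L^2$ and $L^{2+\delta}$ norms of the random fluctuation have the same exponent $\chi$, and that $\chi\neq1/2$. If $\chi=1/2$ and $\Var X_{0,n}=O(n/(\log n)^\beta)$, they obtain only
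\begin{equation}\label{eq:ADH}
\overline\gamma\geq\chi-\tfrac12(\Lambda^{1/\beta}-1),
\end{equation}
where $\overline\gamma$ is the upper exponent and $\Lambda=2$ for associated processes. With the best variance bound for lattice FPP, $\beta=1$ \cite{DHS}, this reads $\overline\gamma\geq0$.

Lower bounds on $a(x)$ that do not involve $\chi$ are much smaller than a power. After the early bounds of \cite{Kesten93,ADH}, Nakajima \cite{Nakajima} proved a constant bound, and a bound of order $(\log\log|x|)^{1/d}$ along suitable points. Ha{\ss}ler \cite{Hassler} proved $a(x)\geq c\sqrt{\log|x|}$ in the plane, for absolutely continuous weights with an exponential moment whose limit shape is not a polygon with at most 40 sides.

More is known when the limit shape is curved. Ganguly and Hegde \cite{GH} improve tail bounds in last-passage percolation under curvature and tail hypotheses. Basu, Sidoravicius and Sly \cite{BSS} and Armstrong and Bou-Rabee \cite{AB} control the tails and the mean by induction on scales in rotationally invariant models. Curvature is not known for any lattice FPP model.

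\subsection{Main goals}

We prove the following.
\begin{enumerate}
\item In FPP, the non-random fluctuation dominates the random one at every point, up to constants (Theorem~\ref{thm:point}).
\item In FPP, the mean absolute deviation controls both the exponential tails and the non-random fluctuation, up to $n^{o(1)}$ (Theorem~\ref{thm:equiv}). Together with item 1, this gives $\gamma=\chi$ unconditionally.
\item For general processes, the loss in \eqref{eq:ADH} can be removed, and any sub-linear variance bound suffices. Under finite-range dependence the hypothesis on the $L^{2+\delta}$ norm can be dropped too (Theorem~\ref{thm:general}).
\item In planar FPP, the non-random fluctuation and the standard deviation reach $n^{1/5-\epsilon}$ (Theorem~\ref{thm:plane}).
\end{enumerate}

\section{Main results}

\subsection{Weak dependence and exponents}

Write $Y'=Y-\E Y$, $Y_\pm=\max(\pm Y,0)$, and $\|Y\|_\psi=\inf\{s>0:\E e^{|Y|/s}\leq2\}$.

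\begin{df}
For FPP and $p\geq1$, with maxima over $x\in\Z^d$, let
\begin{gather*}
A(n)=1+\max_{|x|\leq n}a(x),\qquad S_p(n)=1+\max_{|x|\leq n}\|T(0,x)-h(x)\|_p,\\
Q(n)=1+\max_{|x|\leq n}\|T(0,x)-g(x)\|_\psi .
\end{gather*}
For a general process, let $a_n=\E X_{0,n}-ng$ and, as in \cite{ADH},
\[
\overline\gamma=\limsup_n\frac{\log a_n}{\log n},\qquad \overline\chi_p=\limsup_n\frac{\log\|X_{0,n}'\|_p}{\log n}.
\]
The exponents $\underline\gamma$ and $\underline\chi_p$ are defined with $\liminf$.
\end{df}

For general processes we use one of three conditions. The first two are implied by the conditions with the same numbers in \cite{ADH}. Let $\Sigma_{b,n}=\sum_{i=0}^{b-1}X_{in,(i+1)n}$. Let $\alpha_n(m)$ be the supremum of $|\Pro(E\cap F)-\Pro(E)\Pro(F)|$ over $k$, events $E$ determined by $(X_{in,(i+1)n})_{i<k}$, and events $F$ determined by $(X_{in,(i+1)n})_{i\geq k+m}$.

\medskip\noindent{\bf Condition I} (mixing). There are $c,C>0$ with $cb\Var X_{0,n}\leq\Var\Sigma_{b,n}\leq Cb\Var X_{0,n}$ for all $b,n$. Also $\sup_{m,n}m^\kappa\alpha_n(m)<\infty$ for every $\kappa>0$.

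\medskip\noindent{\bf Condition II} (positive correlation). $\Cov(X_{0,n},X_{n,2n})\geq0$ for all $n$.

\medskip\noindent{\bf Condition III} (finite range). Condition II holds and $X_{0,1}$ has all moments. For some $r_0$ there are $r_0$-dependent sequences $(\hat X_{i,n})_{i\geq0}$, one for each $n$, such that $\sup_{i,n}\|\hat X_{i,n}-X_{in,(i+1)n}\|_p<\infty$ for every $p$.

\subsection{Main theorems}

\begin{thm}\label{thm:point}
Assume \eqref{eq:standing}. There is $C$ such that for all $x\in\Z^d$,
\[
\E|T(0,x)-\E T(0,x)|\leq C\big(1+\E T(0,x)-g(x)\big).
\]
\end{thm}

\begin{thm}\label{thm:equiv}
Assume \eqref{eq:standing} and
\begin{equation}\label{eq:exp}
\E e^{\alpha t_e}<\infty\quad\text{for some }\alpha>0 .
\end{equation}
There is $c>0$, and for each $\epsilon>0$ there is $C_\epsilon$, such that for all $n\geq1$,
\[
c\,S_1(n)\leq A(n)\leq Q(n)\leq C_\epsilon n^\epsilon S_1(n).
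\]
\end{thm}

Since $S_1\leq S_p\leq C_pQ$, we obtain the relation $\gamma=\chi$ at every scale.

\begin{cor}\label{cor:exponents}
Assume \eqref{eq:standing} and \eqref{eq:exp}. For every $p\geq1$, the three sequences
\[
\frac{\log A(n)}{\log n},\qquad\frac{\log S_p(n)}{\log n},\qquad\frac{\log Q(n)}{\log n}
\]
differ by $o(1)$. In particular they have the same upper limit and the same lower limit.
\end{cor}

Thus a bound $\Var T(0,x)\leq C|x|^{2\chi}$ for all $x$, with $\chi\geq0$, already gives exponential concentration around $g(x)$ on the scale $|x|^{\chi+\epsilon}$.

\begin{thm}\label{thm:general}
Assume 1--3 and $\Var X_{0,n}=o(n)$. Then $\overline\gamma\geq\overline\chi_2$ in each of the following cases.
\begin{enumerate}
\item[(a)] Condition I or II holds, and for some $\delta>0$ all $X_{0,n}$ are in $L^{2+\delta}$ and $\overline\chi_{2+\delta}=\overline\chi_2$.
\item[(b)] Condition III holds and $\overline\chi_2>0$.
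\end{enumerate}
\end{thm}

\begin{remark}
Case (a) replaces \eqref{eq:ADH} by $\overline\gamma\geq\chi$, and it contains part 2 of \cite[Theorem~2.3]{ADH}.
\end{remark}

\begin{remark}
We do not prove that the sequences in Corollary~\ref{cor:exponents} converge, or that the exponents are the same in all directions. Theorem~\ref{thm:point} holds at each point, but it concerns the $L^1$ norm. The converse in Theorem~\ref{thm:equiv} uses the maximum over $|x|\leq n$ and loses a factor $n^\epsilon$.
\end{remark}

\section{Examples and a counter-example}

\subsection{A counter-example}
As noted in \cite{ADH}, partial sums of bounded non-degenerate i.i.d.\ variables have $a_n=0$ and $\overline\chi_p=1/2$. They satisfy Conditions I--III. So $o(n)$ cannot be replaced by $O(n)$ in Theorem~\ref{thm:general}, and Theorem~\ref{thm:point} fails for $d=1$.

\subsection{First-passage percolation in a fixed direction}
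Let $X_{m,n}=T(mx,nx)$ with $x\neq0$. Theorem~\ref{thm:point} gives $\underline\gamma\geq\underline\chi_1$ whenever $\underline\chi_1>0$. Under the hypothesis $\underline\chi_2=\overline\chi_{2+\delta}=\chi$ of \cite{ADH}, H\"older's inequality gives $\underline\chi_1=\chi$. Hence $\underline\gamma\geq\chi$ for every $\chi>0$, including $\chi=1/2$.

Under \eqref{eq:exp}, Condition III follows from Harris's inequality and \eqref{eq:hat} below, and $\Var X_{0,n}=O(n/\log n)$ by \cite{DHS}. So Theorem~\ref{thm:general} gives $\overline\gamma\geq\overline\chi_2$ in every lattice direction in which $\overline\chi_2>0$.

\subsection{Planar first-passage percolation}
Let $d=2$, let $t_{\min}$ be the essential infimum of $t_e$, and assume
\begin{equation}\label{eq:useful}
\Pro(t_e=t_{\min})<1/2 .
\end{equation}
Call a unit vector a \emph{direction of curvature} if some Euclidean disc contains $\{g\leq1\}$ and its boundary meets $\{g=1\}$ in that direction. Such directions exist \cite{NP}.

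Under \eqref{eq:standing} and \eqref{eq:useful}, Bates and Chatterjee \cite[Section~3.1]{BC} show that for large $|x|$, every interval of length $c\sqrt{\log|x|}$ misses $T(0,x)$ with probability at least $c$; see also \cite{DHHX}. In a direction of curvature they show the same with length $c|x|^{1/8-\epsilon}$. Theorem~\ref{thm:point} therefore has the following consequence.

\begin{cor}
Let $d=2$ and assume \eqref{eq:standing} and \eqref{eq:useful}. Then $a(x)\geq c\sqrt{\log|x|}$ for all large $|x|$. If $\hat x$ is a direction of curvature and $\epsilon>0$, then $a(\lfloor n\hat x\rfloor)\geq n^{1/8-\epsilon}$ for all large $n$.
\end{cor}

The first bound is that of \cite{Hassler}, without the hypotheses on the limit shape, on absolute continuity and on exponential moments. Theorem~\ref{thm:equiv} gives a larger power.

\begin{thm}\label{thm:plane}
Let $d=2$ and assume \eqref{eq:exp} and \eqref{eq:useful}. For every $\epsilon>0$ and all large $n$,
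\[
\max_{|x|\leq n}\big(\E T(0,x)-g(x)\big)\geq n^{1/5-\epsilon}\quad\text{and}\quad\max_{|x|\leq n}\Var T(0,x)\geq n^{2/5-\epsilon}.
\]
\end{thm}

Newman and Piza \cite{NP} proved $\chi\geq1/8$ in a direction of curvature. They also proved that the larger of $\chi$ and the shape fluctuation exponent is at least $1/5$. We use their argument; the new input is that concentration holds on the scale of the standard deviation.

\subsection{Processes with independent blocks}
In directed FPP, last-passage percolation, directed polymers, bin packing and the longest common subsequence problem, the variables $X_{0,n},X_{n,2n},\ldots$ are independent (see \cite[Section~3]{ADH}; one changes the sign in the super-additive cases). Condition III then holds as soon as $X_{0,1}$ has all moments. In these models, sub-linear variance and $\overline\chi_2>0$ imply $\overline\gamma\geq\overline\chi_2$.

\section{Sketch of the proofs}

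{\bf Step 1: Theorem~\ref{thm:point}.} As in \cite{Kesten93,ADH}, we compare $T(0,mx)$ with a chain of $m$ geodesics through $0,x,2x,\ldots$. We run a second chain alongside the first, and move it away until the two meet with a prescribed small probability. They are then disjoint often enough for the van den Berg--Kesten (BK) inequality to show that their times differ. They also meet often enough that a path can switch to the faster chain. The time saved is at most $ma(x)$ on average, and this bounds the fluctuations.

\medskip\noindent{\bf Step 2: the lower tail.} Suppose that the tail scale $Q$ exceeds the typical fluctuation $S_1$ by a power. Cut a path into $k$ pieces, and call a piece fast if it saves more than $Q/k$. If the path is nearly optimal, its cut points lie in a convex set. Whatever its shape, this set is covered by a number of small copies of itself that is polynomial in $k$. This takes the place of curvature in \cite{GH,BSS,AB}. Markov's inequality and a union bound now show that fast pieces are rare. By the BK inequality a path has few of them, so the lower tail does not grow when the length is multiplied by $k$.

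\medskip\noindent{\bf Step 3: the mean and the upper tail.} Step 2 applies to every linear function that lies below $h$ on a box. A dual form of Alexander's convex hull argument \cite{Alexander} then improves the bound on $A$, and concatenation improves the upper tail. Together these lower the exponent of $Q/S_1$, which is a contradiction.

\section{Proofs}

\subsection{Preliminaries}

In FPP, constants $c,C>0$ may depend on $d$ and on the law of $t_e$. We use Harris's inequality, which says that increasing functions of independent variables are positively correlated, and the following three results.

\begin{itemize}
\item[(F1)] (BK inequality \cite{BK,AGH}.) For finitely many independent weights, the probability that decreasing events $F_1,\ldots,F_j$ are witnessed by disjoint sets of edges is at most $\prod_i\Pro(F_i)$. Also \cite[(4.13)]{aspects}, the probability that there are edge-disjoint paths $\pi_i$ from $u_i$ to $v_i$ with $\sum_iT(\pi_i)\leq t$ is at most $\Pro(\sum_iT_i\leq t)$, where the $T_i$ are independent and distributed as $T(u_i,v_i)$.
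\item[(F2)] (\cite[Proposition~5.8]{aspects}.) If $\Pro(t_e=0)<p_c$, the probability that some self-avoiding path from $0$ has at least $n$ edges and time less than $cn$ is at most $Ce^{-cn}$.
\item[(F3)] (\cite[Theorem~6.2]{ADH}.) There is $M$ such that, with probability at least $1-Ce^{-c|x|}$, all geodesics from $0$ to $x$ lie in $[-M|x|,M|x|]^d$.
\end{itemize}

We take $M$ to be a power of 2. Let $\hat T(u,v)\geq T(u,v)$ be the least time of a path from $u$ to $v$ in the box $u+[-M|v-u|,M|v-u|]^d$. Then
\begin{equation}\label{eq:hat}
\E[\hat T(0,x)-T(0,x)]\leq C,\quad\text{and under \eqref{eq:exp},}\quad\|\hat T(0,x)-T(0,x)\|_\psi\leq C .
\end{equation}
Indeed, the difference vanishes outside an event of probability $Ce^{-c|x|}$, and it is at most a sum $Z$ of $d|x|$ fixed weights. Apply the Cauchy--Schwarz inequality to $Z$, or to $e^{\lambda Z}$ with $\lambda$ small.

Recall that $\E|Y|\leq(\log2)\|Y\|_\psi$ and $\Pro(|Y|\geq t)\leq2e^{-t/\|Y\|_\psi}$. Conversely, if $\Pro(|Y|>t)\leq Ce^{-t/s}$ for all $t\geq0$, then $\|Y\|_\psi\leq C's$.

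\subsection{Proof of Theorem~\ref{thm:point}}

Define
\[
b_m(x)=h(x)-\frac{h(mx)}m=a(x)-\frac{a(mx)}m\geq0 .
\]
By sub-additivity, $b_{2^l}(x)$ is nondecreasing in $l$. The main estimate is the following.

\begin{prop}\label{prop:switch}
There is $C_0$ such that for all $x\neq0$, all integers $J\geq1$ and any median $\mu$ of $\hat T(0,x)$,
\[
\Pro\Big(|\hat T(0,x)-\mu|>C_0J\big(1+b_{32MJ}(x)\big)\Big)\leq\frac1J .
\]
\end{prop}

\subsubsection{Two lanes}

By symmetry, assume that the first coordinate of $x$ is $n=|x|$. For $i\in\Z$ and $j\geq0$, let $\pi_i^j$ be an optimal path for
\[
X_i^j=\hat T\big(je_2+ix,\ je_2+(i+1)x\big),
\]
with ties broken by a fixed translation-invariant rule. We call $\pi_i^j$ \emph{block $i$ of lane $j$}. It lies in the slab $\Lambda_i=\{z:|z_1-in|\leq Mn\}$ and is determined by the weights of the edges in that slab. The slabs $\Lambda_i$ and $\Lambda_{i'}$ are disjoint if $|i-i'|>2M$.

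Let $I=\{-2M,\ldots,2M\}$. Let $F_j$ be the event that $\bigcup_{i\in I}\pi_i^0$ and $\bigcup_{i\in I}\pi_i^j$ share a vertex. We have $\Pro(F_0)=1$, and $\Pro(F_j)=0$ for $j>6Mn$. So we can fix $j$ with
\begin{equation}\label{eq:j}
\Pro(F_j)>\frac1{32J}\geq\Pro(F_{j+1}).
\end{equation}
Put $V=\sum_{i\in I}X_i^0$ and $\tilde V=\sum_{i\in I}X_i^{j+1}$. Let $\xi$ be the change in $V-\tilde V$ when the weights in $\Lambda_0$ are resampled. The variable $\xi$ is symmetric.

\begin{lem}\label{lem:BK}
For $t>0$, we have $\Pro(|X_0^0-\mu|>2t)\leq16\,\Pro(F_{j+1})+32\,\Pro(|\xi|>t)$.
\end{lem}

\begin{proof}
Let $P$ be the conditional law given the weights outside $\Lambda_0$, and let $\beta=P(|\xi|>t)$. Under $P$, $\xi$ is the difference of two independent copies of $V-\tilde V$. By Fubini's theorem there is a number $b$ with $P(|V-\tilde V-b|>t)\leq\beta$. Outside this exceptional event, for every $s$,
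\[
V\leq s\ \Longrightarrow\ \tilde V\leq s-b+t\ \Longrightarrow\ V\leq s+2t .
\]
If the first two events occur and $F_{j+1}$ does not, the two lanes witness them disjointly. By (F1),
\begin{align*}
P(V\leq s)&\leq\beta+P(F_{j+1})+P(V\leq s)\,P(\tilde V\leq s-b+t)\\
&\leq2\beta+P(F_{j+1})+P(V\leq s)\,P(V\leq s+2t).
\end{align*}
Hence $P(V\leq s)P(V>s+2t)\leq2\beta+P(F_{j+1})$.

Write $X=X_0^0$, which has the same law under $P$ and $\Pro$. Let $\nu$ be a $P$-median of the increasing function $V-X$. By Harris's inequality, $P(V\leq s+\nu)\geq\frac12\Pro(X\leq s)$ and $P(V>s+\nu+2t)\geq\frac12\Pro(X>s+2t)$. Therefore
\[
\Pro(X\leq s)\,\Pro(X>s+2t)\leq4\big(2\beta+P(F_{j+1})\big)\quad\text{for all }s .
\]
Taking $s=\mu$, and then $s\uparrow\mu-2t$, bounds each of the two tails by $8(2\beta+P(F_{j+1}))$. Average over the weights outside $\Lambda_0$.
\end{proof}

\subsubsection{Switching between lanes}

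\begin{proof}[Proof of Proposition~\ref{prop:switch}]
Suppose that $\Pro(|X_0^0-\mu|>2t)>1/J$. We must bound $t$. By Lemma~\ref{lem:BK} and \eqref{eq:j},
\begin{equation}\label{eq:xi}
\Pro(|\xi|>t)\geq\frac1{64J}.
\end{equation}

Let $m=32MJ$. For $s=1,\ldots,3J$, \emph{station $s$} consists of the blocks with index in $8Ms+I$. It is determined by the weights in $\{|z_1-8Msn|\leq3Mn\}$, so different stations are independent. We call the first, second and third groups of $J$ stations left, middle and right.

Let $W$ be the walk from $0$ to $mx$ along lane $0$. Let $\tilde W$ be the following walk from $je_2$ to $je_2+mx$. It uses lane $j+1$ for the blocks with $8MJ+4M\leq i<16MJ+4M$, it uses lane $j$ for the other blocks, and it changes lanes by two single edges. Thus $\tilde W$ is in lane $j+1$ at the middle stations and in lane $j$ at the left and right stations. By \eqref{eq:hat},
\begin{equation}\label{eq:walks}
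\E[T(W)+T(\tilde W)]\leq2mh(x)+Cm .
\end{equation}

Let $E$ be the event that the translate of $F_j$ occurs at some left station and at some right station. By \eqref{eq:j}, $\Pro(E)\geq(1-e^{-1/32})^2$. On $E$, choose a meeting of the walks at a left station and one at a right station, together with their positions along both walks. Make this choice using only the weights of the left and right stations. Let $\Theta$ be the time of $W$ between these meetings minus the time of $\tilde W$ between them, and put $\Theta=0$ off $E$. Replacing the slower segment by the faster one gives
\[
T(0,mx)+T(je_2,je_2+mx)\leq T(W)+T(\tilde W)-|\Theta| .
\]
With \eqref{eq:walks}, this yields
\begin{equation}\label{eq:theta}
\E|\Theta|\leq2mb_m(x)+Cm .
\end{equation}

Now resample the weights in $\Lambda_{8Ms}$ for every middle station $s$, and let $\Theta^*$ be the new value of $\Theta$. Only blocks of the middle stations are affected. The event $E$, the chosen meetings and the two lane-changing edges are unchanged. Hence $\Theta-\Theta^*=\mathbf 1_E\sum_s\xi_s$, where the $\xi_s$ are $J$ independent copies of $\xi$, independent of $E$. Conditionally on the $|\xi_s|$, the signs are independent and symmetric, so $\E|\sum_s\xi_s|\geq\E\max_s|\xi_s|$. By \eqref{eq:xi},
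\[
2\E|\Theta|\geq\E|\Theta-\Theta^*|\geq\Pro(E)\,\E\max_s|\xi_s|\geq\Pro(E)(1-e^{-1/64})\,t .
\]
Comparing with \eqref{eq:theta} gives $t\leq CJ(1+b_m(x))$.
\end{proof}

\subsubsection{From quantiles to the first moment}

Let a star denote passage times in an independent environment, and put
\[
\Gamma(x)=\E|T(0,x)-T^*(0,x)|\geq\E|T(0,x)-h(x)| .
\]
Let $Y=\hat T(0,x)-\hat T^*(0,x)$ and $Z=\hat T(x,2x)-\hat T^*(x,2x)$. These variables are symmetric and have the same law. Both increase in the first environment and decrease in the second. We have
\[
|Y+Z|=|Y|+|Z|-2\min(Y_+,Z_-)-2\min(Y_-,Z_+),
\]
and $\Pro(Y>t,Z<-t)\leq\Pro(Y>t)^2$ by Harris's inequality. Thus
\[
\E|Y+Z|\geq2\E|Y|-4\int_0^\infty\Pro(Y>t)^2\,dt .
\]
The variable $\hat T(0,x)+\hat T(x,2x)-T(0,2x)$ is nonnegative, with mean at most $2b_2(x)+C$. Also $\E|Y|\geq\Gamma(x)-C$ and $\Pro(Y>t)\leq\Pro(|\hat T(0,x)-\mu|>t/2)$. It follows that
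\[
2\Gamma(x)\leq\Gamma(2x)+C+4b_2(x)+8\int_0^\infty\Pro(|\hat T(0,x)-\mu|>t)^2\,dt .
\]
Write $32M=2^{l_0}$ and $t_l=C_02^l(1+b_{2^{l+l_0}}(x))$. By Proposition~\ref{prop:switch}, the integral is at most $t_0+\sum_{l\geq0}4^{-l}t_{l+1}$. Therefore
\begin{equation}\label{eq:rec}
\Gamma(x)\leq\tfrac12\Gamma(2x)+C+C\sum_{l\geq1}2^{-l}b_{2^l}(x).
\end{equation}

We iterate \eqref{eq:rec} along $x,2x,4x,\ldots$. The $L^1$ convergence in Kingman's theorem gives $2^{-i}\Gamma(2^ix)\to0$. The numbers $f_i=2^{-i}a(2^ix)$ decrease to $0$, so
\[
\sum_{i\geq0}2^{-i}b_{2^l}(2^ix)=\sum_{i\geq0}(f_i-f_{i+l})=\sum_{i<l}f_i\leq l\,a(x).
\]
We conclude that $\Gamma(x)\leq2C+Ca(x)\sum_l l2^{-l}$. This proves Theorem~\ref{thm:point}.\qed

\subsection{Proof of Theorem~\ref{thm:equiv}}

Write $S=S_1$. The first inequality is Theorem~\ref{thm:point}, and the second follows from $a(x)\leq\E|T(0,x)-g(x)|$. For the third we must show that
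\[
\theta:=\limsup_{n}\frac{\log(Q(n)/S(n))}{\log n}\leq0 .
\]
By \eqref{eq:exp} and sub-additivity, $Q(n)\leq Cn$, so $\theta\leq1$. We assume $\theta>0$ and derive a contradiction.

We start with a standard consequence of (F1), as in \cite{Kesten93,Alexander}.

\begin{lem}\label{lem:skeleton}
Let $f$ be a function and $s>0$ a number such that $\E e^{(f(y)-T(0,y))/s}\leq2$ for all $|y|\leq n$. For a path $\pi$ from $u$ to $v$ with $|v-u|\leq n$, let $G(\pi)=f(v-u)-T(\pi)$.
\begin{enumerate}
\item[(i)] For $j$ prescribed pairs of endpoints, each at distance at most $n$, the probability that they are joined by edge-disjoint paths with $\sum_iG(\pi_i)\geq t$ is at most $2^je^{-t/s}$.
\item[(ii)] The probability that some self-avoiding path from $0$ can be cut into at most $r$ pieces, each of at most $n$ edges, with $\sum_iG(\pi_i)\geq t$, is at most $(4(3n)^d)^re^{-t/s}$.
\end{enumerate}
\end{lem}

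\begin{proof}
For (i), use (F1) and Markov's inequality. For (ii), sum (i) over $j\leq r$ and over the at most $(3n)^{dj}$ sequences of cut points.
\end{proof}

Fix an integer $q$ with $(q-1)\theta\geq3$, so that $q\geq4$. Set
\[
\kappa=\frac{\theta}{4dq+4},\qquad\epsilon=\frac{\kappa\theta}4 .
\]
Choose $C_*\geq1$ with $Q(m)\leq C_*m^{\theta+\epsilon}S(m)$ for all $m\geq1$. For large $N$, put
\[
k=\lceil N^\kappa\rceil,\qquad n=\lceil N/k\rceil,\qquad U=2C_*n^{\theta+\epsilon}S(N).
\]
Constants may now depend on $\theta$ and $C_*$, but not on $N$. We have $U\geq k^2$, and
\begin{equation}\label{eq:input}
Q(m)\leq(m/n)^{\theta+\epsilon}\,U\quad(m\leq N),\qquad\|T(0,y)-h(y)\|_\psi\leq U\quad(|y|\leq n).
\end{equation}
The second bound uses $\|Y'\|_\psi\leq2\|Y\|_\psi$.

Call $\rho\in\R^d$ \emph{admissible} if $\rho\cdot y\leq h(y)$ for all $y\in\Z^d$ with $|y|\leq n$. Taking $y=\pm e_i$ shows that $|\rho|\leq\E t_e$. All estimates below are uniform in the admissible $\rho$. Define
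\[
\tau(u,v)=T(u,v)-\rho\cdot(v-u),\qquad\phi(z)=g(z)-\rho\cdot z,
\]
and $\tau(\pi)=T(\pi)-\rho\cdot(v-u)$ for a path from $u$ to $v$. Then $\tau$ obeys the triangle inequality, and $\phi$ is sub-additive, positively homogeneous and Lipschitz.

Choose $C_1$ with $|\rho\cdot x|\leq C_1N$ for $|x|\leq N$. By (F2) there is a constant $R\geq1$ for which the following event $\mathcal L$ has probability at least $1-Ce^{-cN}$: every self-avoiding path from $0$ with time at most $C_1N$ has at most $RN$ edges.

\subsubsection{Fast paths are rare}

Consider the convex body
\[
K=\{z\in\R^d:\phi(z)\leq k^2U,\ |z|\leq RN\}.
\]
Call a path \emph{fast} if it has at most $n/2$ edges, both of its endpoints lie in $K$, and $\tau(\pi)<-U/k$.

\begin{lem}\label{lem:fast}
For large $N$, the probability that a fast path exists is at most $N^{-\theta/4}$.
\end{lem}

\begin{proof}
By John's theorem \cite{John}, there are a point $z_0$ and a centered ellipsoid $\mathcal E$ with $z_0+\mathcal E\subset K\subset z_0+d\mathcal E$. Let $H=k^q$. By comparing volumes, $K$ is covered by at most $(1+2dH)^d$ translates $w+H^{-1}\mathcal E$. If $z$ is in such a translate, then by the symmetry of $\mathcal E$,
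\[
z-(w-z_0/H)\in H^{-1}K\quad\text{and}\quad(w+z_0/H)-z\in H^{-1}K .
\]
Round $w\pm z_0/H$ to the lattice. This assigns to each $z\in K\cap\Z^d$ two lattice points $z^-$ and $z^+$, taken from a deterministic set of at most $CH^d$ points. With $m=\lceil RN/H\rceil+1$, they satisfy
\[
\phi(z-z^-),\ \phi(z^+-z)\leq\frac{k^2U}H+C\leq\frac{CU}{k^2},\qquad|z^\pm-z|\leq m .
\]
Since $m\leq Cnk^{1-q}$, we have $m\leq n/4$, and \eqref{eq:input} gives $Q(m)\leq CU/k^3$. So outside an event of probability $CN^de^{-ck}$, all the times $T(z^-,z)$ and $T(z,z^+)$ exceed the corresponding values of $g$ by at most $U/k^2$. In that case
\[
\tau(z^-,z),\ \tau(z,z^+)\leq\frac{CU}{k^2}\leq\frac U{4k}\quad\text{for all }z\in K\cap\Z^d .
\]
If in addition there is a fast path from $u$ to $v$, then $\tau(u^-,v^+)<-U/(2k)$ and $|v^+-u^-|\leq n$. Since $\rho$ is admissible,
\[
T(u^-,v^+)<h(v^+-u^-)-\frac U{2k}.
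\]
For a fixed pair, Markov's inequality bounds the probability of this by $2kS(N)/U\leq kn^{-\theta}$. There are at most $CH^{2d}$ pairs, and
\[
CH^{2d}kn^{-\theta}\leq Ck^{2dq+2}N^{-\theta}\leq CN^{-\theta/2}.\qedhere
\]
\end{proof}

\subsubsection{The lower tail}

\begin{prop}\label{prop:lower}
For large $N$, admissible $\rho$ and $|x|\leq N$, we have $\|(\rho\cdot x-T(0,x))_+\|_\psi\leq CU$.
\end{prop}

\begin{proof}
We always have $\tau(0,x)\geq-C_1N$. For $t\leq C_1N$ we have $\Pro(\mathcal L^c)\leq Ce^{-ct/U}$, because $U\geq1$. So it suffices to bound the tail on $\mathcal L$.

Suppose that $\mathcal L$ occurs and $\tau(0,x)<0$. A self-avoiding geodesic from $0$ to $x$ then has at most $RN$ edges. Cut it into $r\leq C_2k$ pieces $\pi_i$ of at most $n/2$ edges, with increments $y_i$. By \eqref{eq:input}, Lemma~\ref{lem:skeleton} applies with $f=h$ and $s=U$. Note that
\begin{equation}\label{eq:pieces}
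\tau(\pi_i)+G(\pi_i)=h(y_i)-\rho\cdot y_i\geq\max(\phi(y_i),0).
\end{equation}
Let $G=\sum_iG(\pi_i)$. Since $k/\log N\to\infty$, part (ii) of the lemma gives
\begin{equation}\label{eq:crude}
\Pro(\mathcal L,\ \tau(0,x)<0,\ G\geq t)\leq N^{Ck}e^{-t/U}\leq e^{-t/(2U)}\quad\text{for }t\geq k^2U .
\end{equation}
By \eqref{eq:pieces}, $G\geq-\tau(0,x)$. So \eqref{eq:crude} is the required tail bound for $t\geq k^2U$.

Now let $0\leq t\leq k^2U$ and suppose that $\tau(0,x)<-t-C_2U$. By \eqref{eq:crude} we may assume $G<k^2U$, at a cost $e^{-k^2/2}\leq e^{-t/(2U)}$. By \eqref{eq:pieces}, each cut point $v$ satisfies
\[
\phi(v)\leq\sum_i\max(\phi(y_i),0)\leq\tau(0,x)+G<k^2U,
\]
so it lies in $K$. The pieces that are not fast therefore contribute at least $-C_2U$ to $\tau(0,x)$. Hence there is at least one fast piece, and the sum of $G(\pi_i)$ over the fast pieces exceeds $t$.

Let $j=\lfloor t/(C_3U\log N)\rfloor$, with $C_3$ to be chosen. The existence of a fast path is a decreasing event on finitely many edges, and the pieces are edge-disjoint. By (F1) and Lemma~\ref{lem:fast}, the probability of more than $j$ fast pieces is at most
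\[
N^{-\theta(j+1)/4}\leq e^{-\theta t/(4C_3U)}.
\]
If there are at most $j$ fast pieces, we sum Lemma~\ref{lem:skeleton}(i) over their number and their endpoints. This gives the bound
\[
\sum_{i=1}^j\big(2(3RN)^{2d}\big)^ie^{-t/U}\leq N^{C_4j}e^{-t/U}.
\]
With $C_3=2C_4$, the right side is at most $e^{-t/(2U)}$. Thus $\Pro(\tau(0,x)<-t-C_2U)\leq Ce^{-ct/U}$ for all $t\geq0$.
\end{proof}

Given $x$, the convexity of $g$ provides $\rho$ with $\rho\cdot x=g(x)$ and $\rho\cdot y\leq g(y)$ for all $y$. This $\rho$ is admissible, so
\begin{equation}\label{eq:lower}
\|(T(0,x)-g(x))_-\|_\psi\leq CU\quad\text{for }|x|\leq N .
\end{equation}

\subsubsection{The mean}

\begin{prop}\label{prop:mean}
For large $N$, we have $A(N)\leq CU\log N$.
\end{prop}

\begin{proof}
Fix $|x|\leq N$. Minimize $\sum_{|y|\leq n}\lambda_yh(y)$ over $\lambda_y\geq0$ with $\sum_y\lambda_yy=x$. This linear program has a solution with at most $d$ nonzero coefficients. By duality, its value is $\rho\cdot x$ for some admissible $\rho$. Let $w=x-\sum_y\lfloor\lambda_y\rfloor y$. Then $w\in\Z^d$, $|w|\leq dn$, and $g(w)\leq\sum_y(\lambda_y-\lfloor\lambda_y\rfloor)h(y)$. By the sub-additivity of $h$ and \eqref{eq:input},
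\begin{equation}\label{eq:hull}
h(x)\leq\sum_y\lfloor\lambda_y\rfloor h(y)+g(w)+a(w)\leq\rho\cdot x+Q(dn)\leq\rho\cdot x+CU .
\end{equation}

It remains to compare $\rho\cdot x$ with $g(x)$. Keep $N$ fixed and let $L\to\infty$. Since $T(0,Lx)/L\to g(x)\leq CN$, (F2) shows that with probability tending to one, a geodesic from $0$ to $Lx$ can be cut into at most $CL$ pieces of at most $N$ edges. By Proposition~\ref{prop:lower}, Lemma~\ref{lem:skeleton}(ii) applies with $N$ in place of $n$, with $f(y)=\rho\cdot y$ and with $s=CU$. Hence
\[
\Pro\big(L\rho\cdot x-T(0,Lx)\geq t\big)\leq N^{CL}e^{-t/(CU)}+o(1).
\]
For $t=C_5LU\log N$ with $C_5$ large, this tends to zero. So $\rho\cdot x\leq g(x)+C_5U\log N$. Insert this in \eqref{eq:hull}.
\end{proof}

\subsubsection{The upper tail}

\begin{lem}\label{lem:upper}
Let $|x|=N$, let $1\leq\ell\leq N$ be an integer, and let $m=\lceil N/\ell\rceil$. Then
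\[
\|(T(0,x)-g(x))_+\|_\psi\leq C\big(Q(m)\log(3N)+\ell A(m)+\ell S(m)\big).
\]
\end{lem}

\begin{proof}
Let $v_i=\lfloor ix/\ell\rfloor$, rounded coordinatewise, and $y_i=v_i-v_{i-1}$. Then $|y_i|\leq m$ and $|y_i-x/\ell|\leq1$. With $Y_i=(\hat T(v_{i-1},v_i)-g(y_i))_+$, we have
\[
T(0,x)-g(x)\leq C\ell+\sum_{i=1}^\ell Y_i .
\]
In a coordinate where $|x|$ is attained, the $y_i$ have the same sign and size at least $m/2$. So the $Y_i$ with $i$ in a fixed residue class modulo $4M+1$ use disjoint boxes, and are independent.

Let $\lambda=\log(3N)$. By \eqref{eq:hat}, for $s$ equal to a large constant times $Q(m)\lambda+\ell A(m)+\ell S(m)$, we have $\E e^{\lambda Y_i/s}\leq2$ and $\E Y_i\leq s/\ell$. For $u\geq0$ we have $e^u\leq1+2u+e^{1-\lambda}e^{\lambda u}$. Therefore $\E e^{Y_i/s}\leq1+4/\ell$. The sum over one residue class thus has $\psi$-norm at most $Cs$, and the triangle inequality finishes the proof.
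\end{proof}

We can now conclude. Since $(1-\kappa)(\theta+\epsilon)\leq\theta-3\epsilon$, we have $U\leq CN^{\theta-3\epsilon}S(N)$. Apply Lemma~\ref{lem:upper} with $\ell=\lceil N^\epsilon\rceil$. By Proposition~\ref{prop:mean}, $\ell A(m)\leq N^{\theta-2\epsilon+o(1)}S(N)$. By the definition of $\theta$, $Q(m)\leq N^{(1-\epsilon)\theta+o(1)}S(N)$. Finally, $\ell S(m)\leq2N^\epsilon S(N)$ and $\epsilon<\theta$. Together with \eqref{eq:lower}, these bounds give $\theta'\in(0,\theta)$ such that
\[
\|T(0,x)-g(x)\|_\psi\leq N^{\theta'}S(N)\quad\text{for all large }N\text{ and }|x|=N .
\]
As $S$ is nondecreasing, $Q(N)\leq CN^{\theta'}S(N)$ for all $N$. This contradicts the definition of $\theta$ and proves Theorem~\ref{thm:equiv}.\qed

\subsection{Proof of Theorem~\ref{thm:general}}

Let $\chi=\overline\chi_2\leq1/2$ and $v_n=n^{-1}\Var X_{0,n}$. Suppose that $\overline\gamma<\chi$. Then $\chi$ is finite, and there is $\eta_0\in(0,1)$ with $a_n\leq n^{\chi-\eta_0}$ for large $n$. We will find $\eta>0$ and a sequence $w_n$ with $cv_n\leq w_n\leq Cv_n$ and
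\begin{equation}\label{eq:dyadic}
w_n\leq w_{2n}+Cn^{2\chi-1-\eta}\quad\text{for large }n .
\end{equation}
Since $w_n\to0$, summing \eqref{eq:dyadic} over $n,2n,4n,\ldots$ gives $v_n\leq Cn^{2\chi-1-\eta}$. This contradicts the definition of $\chi$.

We use the defect $D_{b,n}=\Sigma_{b,n}-X_{0,bn}$, which is nonnegative and has mean at most $ba_n$.

\medskip\noindent{\bf Under Condition II or III.} Take $w_n=v_n$. We first claim that for some $p>2$,
\begin{equation}\label{eq:plus}
\|(X_{0,n}')_+\|_p\leq n^{\chi+o(1)} .
\end{equation}
In case (a) this is part of the hypothesis. In case (b), take $p>1/\chi$ and let $u_n=\|(X_{0,n}-ng)_+\|_p$, which is finite and bounds the left side of \eqref{eq:plus}. For each $\epsilon>0$ we have $\E(X_{0,n}-ng)_+\leq C_\epsilon n^{\chi+\epsilon}$. Rosenthal's inequality \cite{Rosenthal} states that independent $Y_i\geq0$ satisfy
\[
\Big\|\sum_iY_i\Big\|_p\leq C_p\sum_i\E Y_i+C_p\Big(\sum_i\E Y_i^p\Big)^{1/p}.
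\]
For $kn\leq N<k(n+1)$, split $[0,N]$ into $k$ blocks of length $n$ and fewer than $k$ blocks of length one. Apply the inequality to the variables $(\hat X_{i,n}-ng)_+$, $i<k$, in each residue class modulo $r_0+1$. This gives
\[
u_N\leq Ck^{1/p}u_n+C_{k,\epsilon}\,n^{\chi+\epsilon},
\]
where $C$ does not depend on $k$. Fix $k\geq2$ with $Ck^{1/p}\leq k^\chi/2$. Induction on $N$ gives $u_N=O(N^{\chi+\epsilon})$, which proves \eqref{eq:plus}.

Let $D=D_{2,n}$ and $p'=p/(p-1)\in(1,2)$. We have $\|D\|_1\leq2n^{\chi-\eta_0}$ and $\|D\|_2\leq n^{\chi+o(1)}$. By interpolation, $\|D\|_{p'}\leq n^{\chi-2\eta}$ for some $\eta>0$ and all large $n$. Since $D\geq0$,
\[
\Cov(\Sigma_{2,n},D)=\E[\Sigma_{2,n}'D]\leq\|(\Sigma_{2,n}')_+\|_p\|D\|_{p'}\leq n^{2\chi-\eta}.
\]
By positive correlation,
\[
\Var X_{0,2n}\geq\Var\Sigma_{2,n}-2\Cov(\Sigma_{2,n},D)\geq2\Var X_{0,n}-2n^{2\chi-\eta}.
\]
Dividing by $2n$ gives \eqref{eq:dyadic}.

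\medskip\noindent{\bf Under Condition I.} For $i\geq2$, Davydov's inequality \cite{Davydov} gives
\[
|\Cov(X_{0,n},X_{in,(i+1)n})|\leq12\|X_{0,n}'\|_{2+\delta}^2\,\alpha_n(i-1)^{\delta/(2+\delta)}\leq i^{-3}n^{2\chi+o(1)} .
\]
For $i=1$ the last bound follows from the Cauchy--Schwarz inequality. Hence the limit $w_n=\lim_b(bn)^{-1}\Var\Sigma_{b,n}$ exists, and
\begin{equation}\label{eq:mix1}
\big|w_n-(bn)^{-1}\Var\Sigma_{b,n}\big|\leq b^{-1}n^{2\chi-1+o(1)} .
\end{equation}
Condition I gives $cv_n\leq w_n\leq Cv_n$.

Define $\vartheta\in(0,1)$ by $\frac12=\vartheta+\frac{1-\vartheta}{2+\delta}$, and let $\zeta=\vartheta\eta_0/4$. Suppose that $b\leq n^\zeta$. The $L^{2+\delta}$ norms of $\Sigma_{b,n}'$, $X_{0,bn}'$ and $D_{b,n}'$ are at most $n^{\chi+\zeta+o(1)}$, and $\|D_{b,n}'\|_1\leq2n^{\chi+\zeta-\eta_0}$. By interpolation, $\|D_{b,n}'\|_2\leq n^{\chi-3\zeta+o(1)}$. Therefore
\begin{equation}\label{eq:mix2}
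|\Var\Sigma_{b,n}-\Var X_{0,bn}|\leq n^{2\chi-2\zeta+o(1)} .
\end{equation}
By \eqref{eq:mix1} and \eqref{eq:mix2}, $|w_n-v_{bn}|\leq n^{2\chi-1-\zeta/2}$ for large $n$ and $n^\zeta/4\leq b\leq n^\zeta$. Take $b=\lfloor n^\zeta/2\rfloor$ and apply this to the pairs $(n,2b)$ and $(2n,b)$. Both $w_n$ and $w_{2n}$ are then within $n^{2\chi-1-\zeta/2}$ of $v_{2bn}$, which proves \eqref{eq:dyadic}.\qed

\section{Planar first-passage percolation revisited}

We prove Theorem~\ref{thm:plane}. By Theorem~\ref{thm:equiv}, it suffices to show that $Q(n)\geq c(n/\log n)^{1/5}$. The argument follows Newman and Piza \cite{NP}.

By \eqref{eq:useful}, there is $b>t_{\min}$ with $\Pro(t_e<b)<1/2=p_c(2)$. Call an edge \emph{heavy} if $t_e\geq b$. Fix $x$, and let $p_e$ be the probability that $e$ is heavy and lies on a self-avoiding geodesic from $0$ to $x$.

With the other weights fixed, $T(0,x)=\min(\alpha_e,\beta_e+t_e)$, where $\alpha_e$ and $\beta_e$ do not depend on $t_e$. We have $\Pro(\beta_e+b\leq\alpha_e)\geq p_e$. So the function $s\mapsto\E[T(0,x)\mid t_e=s]$ is nondecreasing and has slope at least $p_e$ on $[0,b]$. Its variance is therefore at least $p_e^2\Var\min(t_e,b)=cp_e^2$. These conditional expectations are orthogonal after centering, so Bessel's inequality gives
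\begin{equation}\label{eq:bessel}
\Var T(0,x)\geq c\sum_ep_e^2 .
\end{equation}

Let $\hat x$ minimize $g$ on the Euclidean unit circle, and let $x=\lfloor n\hat x\rfloor$. Then $g(z)\geq g(\hat x)\|z\|_2$ for all $z$, and $g(x)\leq g(\hat x)\|x\|_2+C$. Let $N=4Mn$ and $\Delta=CQ(N)\log n$ with $C$ large. If $\Delta\geq n$, then $Q(N)\geq cn/\log n$, which is more than we need. Assume $\Delta<n$. For large $n$, the following hold together with probability at least $1/2$.
\begin{itemize}
\item All geodesics from $0$ to $x$ lie in $[-Mn,Mn]^2$, by (F3).
\item $|T(u,v)-g(v-u)|\leq\Delta$ for all $u,v$ in this box, by a union bound.
\item Every self-avoiding path from $0$ to $x$ has at least $cn$ heavy edges, by (F2) for the weights $\mathbf 1_{\{t_e\geq b\}}$.
\end{itemize}
On this event, each vertex $v$ of a geodesic satisfies $g(v)+g(x-v)\leq g(x)+3\Delta$. It therefore lies in the ellipse
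\[
\{v:\|v\|_2+\|x-v\|_2\leq\|x\|_2+C\Delta\}.
\]
This ellipse contains at most $Cn\sqrt{n\Delta}$ edges, and the sum of $p_e$ over them is at least $cn$. By \eqref{eq:bessel} and the Cauchy--Schwarz inequality,
\[
CQ(N)^2\geq\Var T(0,x)\geq c\sqrt{n/\Delta}.
\]
Hence $Q(4Mn)^5\geq cn/\log n$. Since $Q$ is nondecreasing, the proof is complete.\qed

\end{document}
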